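\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{examples}[theorem]{Examples}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\renewcommand{\k}{\mathfrak{k}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\ca}{\mathcal}
\newcommand{\on}{\operatorname}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\epsilon}
\renewcommand{\d}{\mathrm{d}}

\begin{document}

\title[The Ehrenpreis--Malgrange theorem]
{The Ehrenpreis--Malgrange theorem for arbitrary symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M=G/K$ be a symmetric space of an arbitrary real Lie group, and let
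$D$ be an invariant differential operator between homogeneous vector
bundles. We prove that on a convex domain in $M$, the system $Du=v$ has a
smooth solution if and only if it has a formal power series solution at
every point. There is a corresponding statement for distributions. For
flat $M$ this is the theorem of Ehrenpreis, Malgrange and Palamodov. The
group $G$ need not be reductive, $K$ need not be compact, and $D$ may be
overdetermined and non-elliptic.

The proof uses no harmonic analysis on $M$. An asymptotic form of
Gelfand's trick shows that at small scales, uniformly in the frequency,
the system decomposes into a compact family of systems with constant
coefficients. Consequences include the Poincar\'e lemma for bi-invariant
systems on every Lie group, and vanishing and approximation theorems for
the sheaves of solutions.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
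Around 1960, Ehrenpreis, Malgrange and Palamodov \cite{eh,mal,pa} settled
the existence problem for linear systems of differential equations with
constant coefficients. On a convex open subset of $\R^n$, such a system
can be solved as soon as its right hand side satisfies the formal
compatibility conditions. Lewy's example \cite{le} shows that this fails
for variable coefficients, and even for left-invariant operators on a Lie
group.

The situation is better for bi-invariant operators. Duflo \cite{du} used
his isomorphism $(S\g)^\g\cong(U\g)^\g$ to compare them with constant
coefficient operators, and proved that they are locally solvable. The
Kashiwara--Vergne method \cite{kv}, and its extension to symmetric spaces
by Rouvi\`ere \cite{ro}, grew out of this comparison. Alekseev and
Meinrenken \cite{am} derived the Duflo--Rouvi\`ere isomorphism from
non-commutative Chern--Weil theory, for symmetric pairs with an
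anti-invariant scalar product, and went on to consider operators on
spinor bundles. As they recall, however, the Duflo--Rouvi\`ere map is not
multiplicative for all symmetric pairs. In this paper we show that the
existence theory for constant coefficients nevertheless carries over to
every invariant system on every symmetric space.

Let $G$ be a real Lie group with an involution $\sigma$, let $K$ be an
open subgroup of the fixed point group, and let $\nabla$ be the canonical
affine connection on $M=G/K$. We call an open set $\Om\subset M$
{\em convex} if it carries a smooth function $\phi$ with positive
definite Hessian $\nabla^2\phi$, such that all the sets
$\Om_b=\{\phi<b\}$ are relatively compact in $\Om$. For $M=\R^n$, the
connected sets of this kind are the usual convex domains. Every point of
$M$ has a basis of convex neighborhoods. A sequence
\begin{equation}\label{eq:seq}
 V\stackrel{D}{\longrightarrow}V'\stackrel{D'}{\longrightarrow}V''
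\end{equation}
of invariant differential operators between homogeneous vector bundles is
{\em formally exact} if it is exact on formal power series at one, hence
every, point of $M$. Every $D$ fits into such a sequence. Our main result
is:
\vskip.15in

\noindent{\bf Theorem A.} {\it Let $\Om$ be a convex open subset of an
arbitrary symmetric space. A formally exact sequence \eqref{eq:seq} is
exact on smooth sections over $\Om$, and on distribution sections over
$\Om$. In particular, for $v\in C^\infty(\Om,V')$ the system $Du=v$ has
a solution $u\in C^\infty(\Om,V)$ if and only if it has a formal power
series solution at each point of $\Om$.}
\vskip.15in

Any Lie group $H$ is a symmetric space for $H\times H$. Theorem A thus
extends Duflo's solvability theorem from single equations to systems.
\vskip.15in

\noindent{\bf Theorem B.} {\it Each point of a Lie group $H$ has a basis
of neighborhoods on which all formally exact sequences of bi-invariant
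operators are exact, for smooth sections and for distributions. If $H$ is
connected, simply connected and nilpotent, they are exact on $H$ itself.}
\vskip.15in

Whether formal exactness implies exactness on smooth germs is the problem
of the Poincar\'e lemma in Spencer's theory \cite{sp}. For invariant
systems we obtain this lemma, together with analogues of the theorems of
Cartan and Runge.
\vskip.15in

\noindent{\bf Theorem C.} {\it Let $\ca{K}$ be the sheaf of smooth
solutions of an invariant system $Du=0$ on a symmetric space. Then
$\ca{K}$ has a fine resolution by invariant differential operators,
starting with $D$. If $\Om$ is convex, then $H^q(\Om,\ca{K})=0$ for
$q>0$, and $\ca{K}(\Om)$ has dense image in $\ca{K}(\Om_b)$ for all $b$.}
\vskip.15in

Earlier results on systems mostly concern Riemannian symmetric spaces of
non-compact type, where the Fourier transform is available. Helgason
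\cite{he} proved that non-zero invariant scalar operators on these spaces
are surjective. Oshima, Saburi and Wakayama \cite{osw} announced the
result for systems on trivial bundles, and the Kashiwara--Schmid theory
\cite{ka} covers resolutions of Harish-Chandra modules. Olbrich and
Palmirotta \cite{op} formulated the statement for all bundles on these
spaces as a conjecture, and proved it for the hyperbolic plane. It is the
case of Theorem A where $\Om=M$ and $\phi$ is the squared distance from a
point. For scalar operators on pseudo-Riemannian semisimple spaces, see
van den Ban and Schlichtkrull \cite{bs}. We know of no earlier theorem,
even a local one, for general systems on non-Riemannian symmetric spaces.

All three theorems follow from a weighted estimate. Given $b\in\R$ and
$\tau\ge1$, define a function on $\Om_b$ by
\begin{equation}\label{eq:Phi}
 \Phi=\tau\,(b-\phi)^{-9}.
\end{equation}

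\noindent{\bf Theorem D.} {\it Let \eqref{eq:seq} be formally exact.
There is an integer $k_0$, and for each convex $\Om$ and each $b$ there
are constants $C,\tau_0$, with the following property. If $v$ is of class
$C^{k_0}$ near $\overline{\Om_b}$, with $D'v=0$, and if $\tau\ge\tau_0$,
then $Du=v$ has a solution on $\Om_b$ with}
$$ \int_{\Om_b}|u|^2e^{-2\Phi}\le
 C\sum_{i\le k_0}\int_{\Om_b}|\nabla^iv|^2e^{-2\Phi}.$$

One cannot prove this by freezing coefficients. In normal coordinates the
curvature changes the top order terms, and for a non-elliptic system such
a change is not a small perturbation. We work instead with the spaces of
all differential consequences of the system up to a given order, and with
the orthogonal projections onto them. After rescaling, these projections
become invariant under $G$ in the limit. The geodesic symmetries then
force their matrix entries to commute (Proposition \ref{prop:gelfand}).
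The joint spectrum consists of polynomial modules with a fixed Hilbert
function (Proposition \ref{prop:rank}). These form a compact space, over
which there is a division theorem with uniform bounds (Theorem
\ref{th:fock}).

Several of the ideas involved are classical. The commutativity argument
is a version of Gelfand's trick. Gaussian weights were used for single
equations by Tr\`eves \cite{tr}, and our limit modules play the role of
H\"ormander's localizations at infinity \cite[Chapter X]{ho2}. The
division theorem combines Spencer's resolution, the compactness underlying
Grothendieck's Quot scheme, Douady's privileged neighborhoods \cite{do},
and H\"ormander's cohomology with bounds \cite[Section 7.6]{ho}.

\section{Invariant systems}\label{sec:systems}
\subsection{Conventions and notation}
We write $\g=\k\oplus\p$ for the eigenspaces of $\sigma$, and put $o=eK$
and $n=\dim\p$. A homogeneous bundle is a bundle $V=G\times_KV_o$, where
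$V_o$ is any finite-dimensional complex $K$-module. We fix a Riemannian
metric on $M$ and Hermitian metrics on all bundles. These are not assumed
to be invariant. Differential operators have smooth coefficients, and are
invariant only if we say so. Let $\Lambda$ be the bundle of densities.
The transpose of $D$ is an operator $D^t:E'\to E$, where
$E=V^*\otimes\Lambda$ and $E'=V'^*\otimes\Lambda$.

\subsection{Compatibility conditions}
Let $\ca{P}(V)$ be the space of linear functionals on sections of $V$
that depend only on a finite jet at $o$. Its algebraic dual is the space
of formal sections. Hence \eqref{eq:seq} is formally exact if and only if
$\ca{P}(V'')\to\ca{P}(V')\to\ca{P}(V)$ is exact.

\begin{lemma}\label{lem:formal}
Let $D:V\to V'$ be an invariant operator.
\begin{enumerate}
\item[(a)] $D$ fits into a formally exact sequence \eqref{eq:seq}.
\item[(b)] The operators $R:V\to\Lambda$ of order $\le j$ whose value at
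each point factors through $D$ are the sections of a homogeneous bundle
$I_j$. Each of them has the form $R=PD$, where $P$ is obtained from $R$
by a smooth bundle map.
\item[(c)] Suppose \eqref{eq:seq} is formally exact. If $v$ is a
distribution with $D'v=0$, then $Pv=0$ for all $P:V'\to\Lambda$ with
$PD=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
The $U\g$-module $\ca{P}(V')$ is finitely generated, and $K$ acts on it
locally finitely. Since $U\g$ is Noetherian, the kernel of
$\ca{P}(V')\to\ca{P}(V)$ is generated by a finite-dimensional
$K$-submodule. Taking this to be $(V''_o)^*$ defines $D'$, and gives (a).
The functionals of order $\le j$ in the image of $\ca{P}(V')$ form a
finite-dimensional $K$-module, which is the image of a finite-dimensional
$K$-submodule of $\ca{P}(V')$. The resulting surjection of bundles has a
smooth right inverse, which gives (b). If $PD=0$, then (b) applied to
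$D'$ shows that $P$ factors through $D'$. This proves (c).
\end{proof}

From now on we fix a formally exact sequence \eqref{eq:seq}. We call $v$
{\em compatible} if $D'v=0$. For smooth $v$, this means that $Du=v$ is
formally solvable at each point. We put $e_j=\on{rank}I_j$.

\subsection{The spaces $\ca{N}_j$}
Let $\ca{N}_j$ be the space of operators of order $\le j$, from functions
to sections of $E$, of the form
$$ f=D^t\circ Q,$$
where $Q$ is a differential operator with compact support. If $f$ is
supported in an open set, we may take $Q$ to be supported there too, by
composing on the right with a cutoff function. Define $\ca{N}^1_j$ in the
same way, using operators on $1$-forms. For $g\in\ca{N}^1_{j-1}$ the
composition $g\,\d$ with the exterior derivative lies in $\ca{N}_j$, and
annihilates the constant function $1$.

We regard $f$, through its coefficients, as a section of a vector bundle.
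By Lemma \ref{lem:formal}(b), transposition is a bijection
$$ T:\ C_c^\infty(M,I_j)\to\ca{N}_j.$$
It is an invariant differential operator of order $\le j$, and has a
differential operator as a left inverse.

\begin{lemma}\label{lem:B}
For each $j$ there is a differential operator $B$ such that
$\langle Bv,f\rangle=\langle v,Q(1)\rangle$ whenever $f=D^tQ\in\ca{N}_j$
and $v$ is compatible near the support of $Q$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:formal}(c) the right hand side does not depend on the
choice of $Q$. By Lemma \ref{lem:formal}(b) we may choose $Q$ in such a
way that $f\mapsto Q(1)$ is given by a differential operator. Let $B$ be
its transpose.
\end{proof}

Let $W_j$ be the space of $E_o$-valued polynomials of degree $\le j$ in
$w=(w_1,\ldots,w_n)$, and put $\partial_i=\partial/\partial w_i$. Given
coordinates $x$ and a trivialization of $E$, we identify
$f=\sum f_\alpha(x)(\partial/\partial x)^\alpha$ with its symbol
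$\sum f_\alpha(x)w^\alpha$, a function with values in $W_j$. The symbol
of $f\circ\partial/\partial x_i$ is $w_if$. For a function $\varphi$, the
symbol of $f\circ\varphi$ is
\begin{equation}\label{eq:module}
 \varphi(x+\partial)f=\sum_\alpha\frac{1}{\alpha!}\,
 \varphi^{(\alpha)}(x)\,\partial^\alpha f .
\end{equation}
An element of $\ca{N}^1_{j-1}$ supported in the chart is an $n$-tuple
$g=(g_i)$ of elements of $\ca{N}_{j-1}$. The maps $g\mapsto g\,\d$ and
$f\mapsto f(1)$ become
$$ \delta g=\sum_iw_ig_i,\qquad \eps f=f|_{w=0}.$$

\subsection{Convex sets}
\begin{examples}\label{ex:convex}
\begin{enumerate}
\item[(a)] In normal coordinates $X\in\p$, the function $|X|^2$ has
positive Hessian near $0$. For small $c>0$ the ball $|X|^2<c$ is
therefore convex, with $\phi=(c-|X|^2)^{-1}$.
\item[(b)] If $G$ is connected, simply connected and nilpotent, then $M$
is convex. To see this, divide $G$ by a $\sigma$-stable central
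one-parameter subgroup. By induction the resulting symmetric space $M'$
is convex, with a function $\phi'$. Either $M=M'$, or $M\to M'$ is an
affine map and a principal $\R$-bundle, generated by a parallel vector
field $Z$. In the second case choose a function $s$ with $Zs=1$. Then
$\nabla^2s$ is the pull-back of a tensor $\beta$ on $M'$. Composing
$\phi'$ with a rapidly increasing convex function, we may assume
$\nabla^2\phi'\pm\beta>0$. Now take $\phi=\phi'+\sqrt{1+s^2}$.
\end{enumerate}
\end{examples}

\section{Division in Fock space}\label{sec:fock}
This Section deals with constant coefficients only.

\subsection{The space $\ca{Q}$}
Let $\ca{Q}$ be the set of sequences $N=(N_j)_{j\ge0}$ of subspaces
$N_j\subset W_j$ such that
$$ \dim N_j=e_j,\qquad N_j+\sum_iw_iN_j\subset N_{j+1}.$$
It is a closed subset of a product of Grassmannians, hence compact and
metrizable. The translations $e^{z\cdot\partial}$, for $z\in\C^n$, act on
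$\ca{Q}$. Given $N\in\ca{Q}$ and $m\ge n$, let $\ca{V}_j$ be the
holomorphic vector bundle over $\C^n$ with fibers
$$ \ca{V}_j(z)=e^{z\cdot\partial}N_{m-j}\otimes\wedge^j\C^n
 \subset W_{m-j}\otimes\wedge^j\C^n.$$
It carries the metric induced by a fixed inner product on the space on
the right. Let $\iota_i$ be the contractions on $\wedge\C^n$. The Koszul
differential $\delta=\sum w_i\iota_i$ defines a complex of sheaves of
holomorphic sections,
\begin{equation}\label{eq:spencer}
 0\to\ca{V}_n\stackrel{\delta}{\to}\cdots\stackrel{\delta}{\to}
 \ca{V}_1\stackrel{\delta}{\to}\ca{V}_0\stackrel{\eps}{\to}
 \ca{O}\otimes E_o .
\end{equation}

\begin{lemma}\label{lem:spencer}
If $m$ is sufficiently large, \eqref{eq:spencer} is exact for all
$N\in\ca{Q}$.
\end{lemma}
\begin{proof}
Let $S=\C[w_0,\ldots,w_n]$. By homogenization, $\tilde N=\bigoplus N_j$
is a graded submodule of $S\otimes E_o$ with Hilbert function $(e_j)$.
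Its graded Betti numbers are at most those of its initial submodule,
which is monomial and has the same Hilbert function. By Maclagan's theorem
\cite{mac}, any infinite set of monomial ideals contains two comparable
ones. The same follows for monomial submodules, by treating a basis of
$E_o$ as further variables. Hence only finitely many initial submodules
occur. For large $m$, every $\tilde N$ therefore has a graded free
resolution $L_\bullet$ whose generators all have degree $\le m$.

Let $R=\C[w_0,z]$ be the part of degree $\ge0$ in $S[w_0^{-1}]$, where
$z_i=w_i/w_0$. The Koszul complex of the elements $w_i-z_iw_0$ of $S[z]$
is a free resolution of the $S$-module $R$. Tensor it with $\tilde N$ and
take the part of degree $m$. The result is the complex of polynomial
sections of $\ca{V}_\bullet$, trivialized by $e^{z\cdot\partial}$. Its
homology is thus the homology of $(L_\bullet\otimes_SR)_m$. By the bound
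on degrees, this complex equals $L_\bullet[w_0^{-1}]_m$. The latter is a
resolution of $\tilde N[w_0^{-1}]_m\subset\C[z]\otimes E_o$. So
\eqref{eq:spencer} is exact on polynomial sections, and the Lemma follows
since $\ca{O}$ is flat over $\C[z]$.
\end{proof}

We fix such an integer $m$, larger than the order of $D$.

\subsection{The division theorem}
For an entire function $F$ with values in a Hilbert space, put
$$ \|F\|^2=\int_{\C^n}|F(z)|^2e^{-|\on{Re}z|^2}.$$

\begin{theorem}\label{th:fock}
There is a constant $C$ with the following property. For every
$N\in\ca{Q}$ and every holomorphic section $F$ of $\ca{V}_0$ of finite
norm, there is a holomorphic section $F_1$ of $\ca{V}_1$ with
\begin{equation}\label{eq:fock}
 \|F_1\|\le C\|F\|,\qquad \|F-\delta F_1\|\le C\|\eps F\|.
\end{equation}
\end{theorem}

We postpone the proof to the appendix. In contrast to the usual division
theorems, no power of $|z|$ is lost. We will need a version with
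coefficients. Let $\ca{H}$ be a Hilbert space with a unital
$*$-representation of $C(\ca{Q})$. The orthogonal projection onto $N_j$
is a continuous function $\ca{Q}\to\on{End}(W_j)$, so it defines a
projection on $\ca{H}\otimes W_j$. Call its range $\ca{S}_j$.

\begin{corollary}\label{cor:fock}
Let $F$ be entire, of finite norm, with
$F(z)\in e^{z\cdot\partial}\ca{S}_m$. Then there is an entire $F_1$ with
$F_1(z)\in e^{z\cdot\partial}\ca{S}_{m-1}\otimes\C^n$ that satisfies
\eqref{eq:fock}. The constant does not depend on $\ca{H}$.
\end{corollary}
\begin{proof}
Decomposing $\ca{H}$ into cyclic subspaces, we may assume
$\ca{H}=L^2(\ca{Q},\mu)$. Then $F$ is a square integrable family of
sections $F^N$ of the bundles $\ca{V}_0$. The Hilbert space of sections
of $\ca{V}_1$ is cut out of a fixed Hilbert space by countably many
functionals, given by evaluation at rational points, which depend
continuously on $N$. These spaces hence form a measurable field. For each
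$N$, let $F_1^N$ minimize $\|F^N-\delta F_1^N\|$, and have least norm
subject to this. By Theorem \ref{th:fock}, $\delta$ maps onto $\ker\eps$
with a uniform bound, so $F_1^N$ exists and satisfies \eqref{eq:fock}
with a uniform constant. It is measurable in $N$, being the limit of
$(\delta^*\delta+t)^{-1}\delta^*F^N$ as $t\to0$.
\end{proof}

\section{Flat limits}\label{sec:limits}
In this Section we construct representations of $C(\ca{Q})$ from the
system $D$ on the curved space $M$.

\subsection{Rescaling}\label{subsec:scaling}
A {\em scaling sequence} consists of numbers $\lambda_\nu\to\infty$,
linear isomorphisms $A_\nu:\R^n\to\p$, and linear forms $\ell_\nu\in\p^*$,
with
\begin{equation}\label{eq:scaling}
 \|A_\nu\|=O(\lambda_\nu^{-1/2}),\qquad
 \|A_\nu^{-1}\|=O(\lambda_\nu^{11/20}),\qquad
 |\ell_\nu|=O(\lambda_\nu).
\end{equation}
We use the charts
$$ x\mapsto\exp(A_\nu x)K,\qquad
 (y,Z)\mapsto\exp(A_\nu y)\exp(\lambda_\nu^{-3/4}Z)$$
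on $M$ and $G$, where $x,y\in\R^n$ and $Z\in\k$. Homogeneous bundles are
trivialized by the section $\exp(A_\nu x)$. Let $O_\nu\subset\R^n$ be the
pre-image under $A_\nu$ of a fixed small ball in $\p$. We view $\ell_\nu$
as a linear function of $x$. A sequence $h=(h_\nu)$ in $G$ is called
{\em bounded} if its coordinates $(y_\nu,Z_\nu)$ are bounded.

In the rescaled basis of $\g$, the structure constants for $[\p,\p]$,
$[\k,\p]$ and $[\k,\k]$ are respectively $O(\lambda_\nu^{-1/4})$,
$O(\lambda_\nu^{-7/10})$ and $O(\lambda_\nu^{-3/4})$. They all tend to
zero. By the Campbell--Hausdorff formula, the multiplication in $G$
converges to addition, the action on $M$ converges to
$(y,Z)\cdot x=x+y$, and the Christoffel symbols of $\nabla$ converge to
zero. Here convergence is uniform on bounded sets, with all derivatives.

In unscaled normal coordinates, $\exp(Z)$ acts linearly on $X\in\p$. For
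$Y\in\p$, the point $\exp(Y)\cdot X$ is an odd function of $(X,Y)$. Hence
$$ \exp(Y)\exp(Z)\cdot X=X+Y+O\big(|Z||X|+|X|^3+|Y|^3\big).$$
For bounded $h$ and $x$ the error is $O(\lambda_\nu^{-5/4})$, so that
\begin{equation}\label{eq:ell}
 \ell_\nu(h_\nu x)-\ell_\nu(x)-\ell_\nu(y_\nu)\to0.
\end{equation}

For small $X,X'\in\p$, define $Y\in\p$ by
$$ e^Y=e^{X'}\big(e^{-X'}e^{2X}e^{-X'}\big)^{1/2}e^{X'}.$$
This is a Lie series with linear part $X+X'$. It satisfies
$e^{-Y}e^{2X}e^{-Y}=e^{-2X'}$, and hence also
$e^{-Y}e^{2X'}e^{-Y}=e^{-2X}$. The local embedding
$hK\mapsto h\sigma(h)^{-1}$ of $M$ takes $X$ to $e^{2X}$. Thus $e^{-Y}$
takes $X$ to $-X'$ and $X'$ to $-X$. In the rescaled charts we obtain
$G$-valued maps $q_\nu(x,x')$, bounded with all derivatives on bounded
sets, with
\begin{equation}\label{eq:swap}
 q_\nu(x,x')\cdot x=-x',\qquad q_\nu(x,x')\cdot x'=-x.
\end{equation}

\subsection{Gelfand's trick}
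Fix a free ultrafilter on the set of indices. From now on, limits in
$\nu$ are taken along it. Let $\hat{\ca{H}}$ be the ultrapower of
$L^2(\R^n)$. This is the Hilbert space of bounded sequences $(f_\nu)$,
with norm $\lim\|f_\nu\|$, modulo those of norm zero. Let $\ca{H}$ be the
closure of the set of sequences with uniformly bounded supports. We impose
no bound on the frequencies of the $f_\nu$.

A bounded sequence of operators $(S_\nu)$ acts on $\hat{\ca{H}}$, with
norm $\lim\|S_\nu\|$. In particular, bounded functions of $x$ act. A
bounded sequence $h$ in $G$ defines an operator
$U_h(f_\nu)=(f_\nu\circ h_\nu)$ on $\ca{H}$. It is unitary, since the
Jacobians tend to $1$.

Let $\ca{A}$ be the $*$-algebra of operators on $\ca{H}$ which commute
with all $U_h$, and which are restrictions of operators $(S_\nu)$
commuting with the orthogonal projection $\hat{\ca{H}}\to\ca{H}$.

\begin{proposition}\label{prop:gelfand}
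The algebra $\ca{A}$ is commutative.
\end{proposition}
\begin{proof}
Put $Jf(x)=\overline{f(-x)}$ and $S^\sharp=JS^*J$. On Schwartz kernels,
$S^\sharp(x,x')=S(-x',-x)$. This operation reverses products, so it
suffices to show that $S^\sharp=S$ on $\ca{H}$ for all
$S=(S_\nu)\in\ca{A}$.

Let $\chi\in C_c^\infty(\R^n)$ be real and even, and let $S_\nu^h$ be the
operator with kernel $\chi(x)S_\nu(hx,hx')\chi(x')$. For every bounded
sequence $h$ we have
$$(S_\nu^{h_\nu})=\chi U_hSU_h^*\chi=\chi S\chi=(S_\nu^e).$$
It follows that
\begin{equation}\label{eq:almost}
 \lim_\nu\,\sup_h\|S_\nu^h-S_\nu^e\|=0,
\end{equation}
where $h$ ranges over any fixed bounded set in the chart of $G$.

Choose a fixed bump function $\theta\ge0$ in this chart, and a right Haar
measure $dh$, depending on $\nu$, with $\int\theta\,dh=1$. Put
$\theta_h(x,x')=\theta(h\,q_\nu(x,x')^{-1})$, so that
$\int\theta_h\,dh=1$. Write $\odot$ for the product of a kernel with a
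smooth function. By \eqref{eq:swap} and right invariance,
$$ \int\theta(h)\,(S_\nu^h)^\sharp\,dh=\int\theta_h\odot S_\nu^h\,dh.$$
Indeed, this is a change of variables if $S_\nu$ has a smooth kernel, and
it follows in general by bounded weak approximation. Therefore
$$ (S_\nu^e)^\sharp-S_\nu^e=\int\theta_h\odot(S_\nu^h-S_\nu^e)\,dh
 -\int\theta(h)\,(S_\nu^h-S_\nu^e)^\sharp\,dh.$$
For $x,x'$ near the support of $\chi$, the functions $\theta_h$ vanish
for $h$ outside a bounded set, and they are bounded with all derivatives,
uniformly in $h$ and $\nu$. Cutting them off and writing them as Fourier
integrals in $(x,x')$, we see that the maps $\theta_h\odot$ are uniformly
bounded for the operator norm. By \eqref{eq:almost}, the right hand side
tends to zero. Thus $\chi S^\sharp\chi=\chi S\chi$ for all $\chi$, as
required.
\end{proof}

\subsection{Admissible families}
Let $W$ be a finite-dimensional Hermitian space with commuting nilpotent
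endomorphisms $\partial_1,\ldots,\partial_n$. Formula \eqref{eq:module}
defines an action of smooth functions on $C_c^\infty(\R^n,W)$.

\begin{definition}
A sequence of subspaces $\ca{S}_\nu\subset C_c^\infty(\R^n,W)$ is
{\em admissible} if the following hold.
\begin{enumerate}
\item[(i)] Each $\ca{S}_\nu$ is stable under all $\varphi(x+\partial)$.
\item[(ii)] For each bounded sequence $h$ there are $\on{End}(W)$-valued
functions $c_\nu$, tending to $1$ locally uniformly, with the following
property. If $f_\nu\in\ca{S}_\nu$ have uniformly bounded supports, then
$c_\nu\,(f_\nu\circ h_\nu)\in\ca{S}_\nu$ for large $\nu$.
\end{enumerate}
Its {\em limit} $\ca{S}\subset\ca{H}\otimes W$ is the closure of the set
of bounded sequences $f_\nu\in\ca{S}_\nu$ with uniformly bounded
supports.
\end{definition}

Let $\Pi_\nu$ and $\Pi$ be the orthogonal projections onto
$\overline{\ca{S}_\nu}$ and $\ca{S}$.

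\begin{lemma}\label{lem:proj}
For an admissible sequence, $\Pi$ is the restriction of $(\Pi_\nu)$, and
its matrix entries lie in $\ca{A}$.
\end{lemma}
\begin{proof}
Let $\chi$ be a cutoff function equal to $1$ near $0$, and put
$\chi_L(x)=\chi(x/L)$. As $L\to\infty$, the difference
$\chi_L(x+\partial)-\chi_L(x)$ tends to zero in norm, while $\chi_L(x)$
tends strongly to the projection onto $\ca{H}\otimes W$. By (i), this
projection therefore maps the range of $(\Pi_\nu)$ into $\ca{S}$, which
is contained in that range. Hence it commutes with $(\Pi_\nu)$, and the
restriction of $(\Pi_\nu)$ is $\Pi$. By (ii), $\ca{S}$ is stable under
the unitary operators $U_h\otimes1$ and their inverses. So $\Pi$ commutes
with them.
\end{proof}

Our main example is
$$ \ca{S}_{j,\nu}=\{e^{\ell_\nu}f\,:\ f\in\ca{N}_j,\
 \on{supp}f\subset O_\nu\}\subset C_c^\infty(\R^n,W_j).$$
Condition (i) holds because $\ca{N}_j$ is stable under
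$f\mapsto f\circ\varphi$. For (ii), recall that $\ca{N}_j$ is
$G$-invariant. The maps $h_\nu$ approach translations in $C^\infty$, and
their action on the fibers of $E$ approaches the identity. Hence they act
on symbols by $f\mapsto c_\nu\,(f\circ h_\nu)$ with $c_\nu\to1$. By
\eqref{eq:ell}, the factor $e^{\ell_\nu}$ changes $c_\nu$ only by a
constant, which may be dropped, and by a function tending to $1$. We
denote the limit by $\ca{S}_j$, and its projection by $\Pi_j$.

\subsection{The Hilbert function}
By Proposition \ref{prop:gelfand}, we may view $\Pi$ as a continuous
family of projections in $W$, parametrized by the spectrum of the
commutative $C^*$-algebra $\overline{\ca{A}}$. Its rank is the function
$\on{tr}_W\Pi\in\ca{A}$. We now show that no equations are lost or gained
in the limit.

\begin{proposition}\label{prop:rank}
The projection $\Pi_j$ has constant rank $e_j$.
\end{proposition}
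\begin{proof}
For any admissible sequence put $\Theta_\nu=\on{tr}_W\Pi_\nu-e_j$ and
$\Theta=\on{tr}_W\Pi-e_j$. Fix a cutoff function $0\le\chi\le1$, equal to
$1$ near $0$. We claim that
\begin{equation}\label{eq:integer}
 \lim\|\chi\Theta_\nu\chi\|=\|\Theta\|\in\Z.
\end{equation}
The operator $\Theta$ is self-adjoint, with spectrum in $\Z$. For
$\eta\in\R^n$, condition (i) gives
$e^{-i\eta\cdot x}\ca{S}=e^{i\eta\cdot\partial}\ca{S}$. The constant
invertible matrix $e^{i\eta\cdot\partial}$ does not change the rank at
any point of the spectrum. Hence $\Theta$ commutes with all
$e^{i\eta\cdot x}$, and so with all functions in $C_c^\infty(\R^n)$. It
also commutes with the $U_h$. Each of its eigenspaces thus contains a
non-zero vector supported where $\chi=1$. This gives
$\|\chi\Theta\chi\|=\|\Theta\|$, and proves the claim.

We now deform $\ca{S}_{j,\nu}$ into a space with constant coefficients.
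For a section $R$ of $I_j$, let $\mathbf{j}R$ be its Taylor polynomial of
order $j$, in our chart and trivialization. For $t\ge0$ put
$$ \ca{S}_\nu^t=\{e^{\ell_\nu}(\mathbf{j}R,\ t\,TR)\,:\
 R\in C_c^\infty(O_\nu,I_j)\}.$$
Let $\partial_i$ act on Taylor polynomials as multiplication by the $i$th
variable. Then $\mathbf{j}(\varphi R)=\varphi(x+\partial)\mathbf{j}R$,
and similarly for $T$. Bounded sequences in $G$ act on jets, as they do
on symbols, with matrices $c_\nu\to1$. Hence $(\ca{S}_\nu^{t_\nu})$ is
admissible for {\em every} choice of the numbers $t_\nu\ge0$. Denote the
associated operators by $\Pi_\nu^t$ and $\Theta_\nu^t$.

For $t=0$ we may replace $O_\nu$ by $\R^n$ without changing the limit.
The projection is then a Fourier multiplier of constant rank $e_j$. By
\eqref{eq:integer}, $\lim\|\chi\Theta_\nu^0\chi\|=0$.

For fixed $\nu$, the closure of $\ca{S}_\nu^t$ is the image of the
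Sobolev space $H_0^j(O_\nu,I_j)$ under a map which is bounded below and
norm continuous in $t$. So $\Pi_\nu^t$ is norm continuous in $t$. It
follows that for almost all $\nu$,
\begin{equation}\label{eq:half}
 \|\chi\Theta_\nu^t\chi\|<1/2\quad\text{for all }t\ge0.
\end{equation}
Otherwise we could choose $t_\nu$ so that this norm equals $1/2$ for
almost all $\nu$, contrary to \eqref{eq:integer}.

Finally, fix $\nu$ and let $t\to\infty$. Every vector in
$0\oplus\ca{S}_{j,\nu}$ is a limit of vectors in $\ca{S}_\nu^t$.
Conversely, suppose that $(\mathbf{j}R_t,t\,TR_t)$ stays bounded. Any weak
limit $R$ of the $R_t$ satisfies $TR=0$, hence is zero. Thus all weak
limits of bounded families of vectors in $\overline{\ca{S}_\nu^t}$ lie in
$0\oplus\overline{\ca{S}_{j,\nu}}$. These two facts imply that
$\Pi_\nu^t$ converges strongly to the projection onto
$0\oplus\overline{\ca{S}_{j,\nu}}$. By \eqref{eq:half}, the sequence
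$(\ca{S}_{j,\nu})$ has $\lim\|\chi\Theta_\nu\chi\|\le1/2$. Now
\eqref{eq:integer} gives $\Theta=0$.
\end{proof}

We have $\ca{S}_j+\sum w_i\ca{S}_j\subset\ca{S}_{j+1}$. These inclusions
are identities between the entries of the $\Pi_j$, so they hold at each
point of the spectrum of $\overline{\ca{A}}$. By Proposition
\ref{prop:rank}, the $\Pi_j$ therefore define a continuous map from this
spectrum to $\ca{Q}$. We obtain a representation of $C(\ca{Q})$ on
$\ca{H}$, for which the $\ca{S}_j$ are the spaces in Corollary
\ref{cor:fock}.

\subsection{Division in the limit}
Let $1_L$ be the characteristic function of the ball $|x|\le L$, and put
$\|f\|_L=\|1_Le^{|x|^2/2}f\|$.

\begin{proposition}\label{prop:limit}
There is a constant $C$, independent of the scaling sequence and of
$L\ge2$, with the following property. Suppose $f\in\ca{S}_m$ is
represented by elements of $\ca{S}_{m,\nu}$ supported in $|x|\le L$. Then
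there exists $g\in\ca{S}_{m-1}\otimes\C^n$ with
$$ \|g\|_L\le C\|f\|_L,\qquad\|f-\delta g\|_L\le C\|\eps f\|_L.$$
\end{proposition}
\begin{proof}
Write $z=\xi+i\eta$, and put $s=L^{-2}$ and $c_s=(2s/\pi)^{n/2}$. For any
vector $u$, the Gaussian integral shows that
\begin{equation}\label{eq:gauss}
 \int\|1_Le^{-\xi\cdot x}u\|^2e^{-(1\pm2s)|\xi|^2}d\xi
 \ \asymp\ \|u\|_L^2,
\end{equation}
with constants independent of $L$. Consider the entire function
$$ F(z)=e^{sz\cdot z-z\cdot x}f.$$
By (i) we have $e^{-z\cdot(x+\partial)}f\in\ca{S}_m$, so that
$F(z)\in e^{z\cdot\partial}\ca{S}_m$. Integrating over $\eta$ and using
\eqref{eq:gauss}, we find
$$ c_s\|F\|^2\asymp\|f\|_L^2,\qquad
 c_s\|\eps F\|^2\asymp\|\eps f\|_L^2.$$

An entire function $H$ of finite norm is bounded on each set
$|\xi|\le\text{const}$, by the mean value inequality. Define
$$ \ca{R}H=c_s\int e^{-s|\eta|^2+i\eta\cdot x}H(i\eta)\,d\eta.$$
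Then $\ca{R}F=f$, and $\ca{R}$ commutes with $\delta$. By Cauchy's
theorem,
$$ 1_L\ca{R}H=c_s\int1_Le^{sz\cdot z+z\cdot x}H(z)\,d\eta$$
for every $\xi$. The Cauchy--Schwarz inequality gives
$$ \|1_Le^{-\xi\cdot x}\ca{R}H\|^2\le
 c_s\,e^{2s|\xi|^2}\int\|H(\xi+i\eta)\|^2d\eta.$$
Hence $\|\ca{R}H\|_L^2\le C\,c_s\|H\|^2$, by \eqref{eq:gauss}.

Let $F_1$ be given by Corollary \ref{cor:fock}, and put $g=\ca{R}F_1$. By
(i), the vector $e^{i\eta\cdot x}F_1(i\eta)$ lies in
$\ca{S}_{m-1}\otimes\C^n$ for all $\eta$, and so does $g$. The two
estimates follow from \eqref{eq:fock}, taking $H=F_1$ and
$H=F-\delta F_1$.
\end{proof}

\section{The weighted estimate}\label{sec:estimate}
\subsection{The Hessian metric}
Fix a convex set $\Om$ and a number $b$, and let $\Phi$ be as in
\eqref{eq:Phi}. Put $r=b-\phi$ and $\lambda=\tau r^{-10}$. On $\Om_b$ we
have $\lambda\ge c\tau$ for some $c>0$, and $r^{-1}\le\lambda^{1/10}$.
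Furthermore $\d\Phi=9\lambda\,\d\phi$, and
$$ \gamma:=\nabla^2\Phi=
 9\lambda\,\big(\nabla^2\phi+10r^{-1}\d\phi\otimes\d\phi\big).$$
So $\gamma$ is a Riemannian metric on $\Om_b$, whose eigenvalues lie
between constant multiples of $\lambda$ and of $\lambda^{11/10}$.

Write each $p\in\Om_b$ as $h_pK$, with $h_p$ in a fixed compact subset of
$G$. Use $h_p$ to identify $T_pM$ with $\p$, and choose an isometry
$A:\R^n\to(\p,\gamma_p)$. This gives a chart $x\mapsto h_p\exp(Ax)K$. Let
$B_L(p)$ be the image of the ball $|x|<L$. For any points
$p_\nu\in\Om_b$ and any $\tau_\nu\to\infty$, the data $\lambda(p_\nu)$,
$A_\nu$ and $\ell_\nu=\d\Phi_{p_\nu}$ satisfy \eqref{eq:scaling}.

Fix $L$ and let $\tau\to\infty$. Since $\|A\|=o(r)$, the ball $B_L(p)$
lies in $\Om_b$, and $r/r(p)\to1$ on it. The derivatives of $\Phi$ of
order $k\ge1$ in the chart are
$$ O\big(\lambda\,r^{1-k}\|A\|^k\big)=O\big(\lambda^{(9-4k)/10}\big).$$
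For $k\ge3$ they tend to zero. The unscaled Christoffel symbols vanish at
the center of the chart, so their contribution to $\gamma$ is
$O(\lambda\|A\|^3)$, which also tends to zero. Hence
\begin{equation}\label{eq:model}
 \Phi=\Phi(p)+\ell(x)+\tfrac12|x|^2+o(1),\qquad
 \gamma=\sum_i\d x_i^2+o(1)
\end{equation}
on $B_L(p)$, with all derivatives and uniformly in $p$.

An operator $f$ on functions or on $1$-forms can be written uniquely as
$\sum_kf_k\cdot\nabla^k$, where the coefficient $f_k$ is symmetric in the
indices paired with $\nabla^k$. Using $\gamma$ on all tangent indices,
put
$$ |f|^2=\sum_k|f_k|_\gamma^2,\qquad
 \|f\|_U^2=\int_U|f|^2e^{2\Phi},\qquad\|f\|=\|f\|_{\Om_b}.$$
For large $\tau$, depending on $L$, the norm $\|f\|_{B_L(p)}$ is
comparable to $\|e^{\ell}f\|_L$ multiplied by a positive number. This
number depends on $p$ and $\tau$, but is the same for all types of $f$.
The constants in the comparison do not depend on $L$, $p$ or $\tau$.

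\begin{lemma}\label{lem:local}
There is a constant $C$ such that for each $L\ge2$, the following holds
when $\tau$ is large enough. If $p\in\Om_b$ and $f\in\ca{N}_m$ is
supported in $B_L(p)$, there exists $g\in\ca{N}^1_{m-1}$ with
$$ \|g\|_{B_L(p)}\le C\|f\|,\qquad
 \|f-g\,\d\|_{B_L(p)}\le C\|f(1)\|+L^{-1}\|f\|.$$
\end{lemma}
\begin{proof}
Let $C$ be larger than the constant in Proposition \ref{prop:limit}
multiplied by the comparison constants. Suppose that for some $L$ there
are counterexamples $(p_\nu,f_\nu)$ with $\tau_\nu\to\infty$. Translate
them to $o$. After multiplication by constants, we may assume
$\|e^{\ell_\nu}f_\nu\|_L=1$. Apply Proposition \ref{prop:limit} to
$(e^{\ell_\nu}f_\nu)$. The resulting vector lies in the range of the
projection $(\Pi_{m-1,\nu})$. It is therefore represented by a sequence
$(e^{\ell_\nu}g_\nu)$ with $g_\nu\in\ca{N}^1_{m-1}$. The two inequalities
hold strictly in the limit, so they hold for $g_\nu$ for almost all
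$\nu$. This is a contradiction.
\end{proof}

\begin{theorem}\label{th:division}
There are constants $C,\tau_0$ such that for $\tau\ge\tau_0$ and all
$f\in\ca{N}_m$ supported in $\Om_b$,
$$ \inf_g\|f-g\,\d\|\le C\|f(1)\|.$$
Here $g$ ranges over the elements of $\ca{N}^1_{m-1}$ supported in
$\Om_b$.
\end{theorem}
\begin{proof}
In this proof $C$ denotes constants independent of $L$ and $\tau$, and
$\tau$ is large depending on $L$. Choose a maximal set of points
$p_i\in\Om_b$ with mutual $\gamma$-distances at least $L/2$. By
\eqref{eq:model}, the balls $B_i=B_L(p_i)$ form a locally finite cover of
multiplicity at most $C$. Take a fixed bump function of $x/L$ in each
chart, equal to $1$ for $|x|\le2L/3$. Normalizing these, we obtain
$\chi_i\in C_c^\infty(B_i)$ with
$$ \sum_i\chi_i^2=1,\qquad
 |\nabla^k\chi_i|_\gamma\le C/L\quad(1\le k\le m).$$
The operators $f_i=f\circ\chi_i$ lie in $\ca{N}_m$, and only finitely
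many are non-zero. Pointwise,
$$ |f_i|\le C|f|,\qquad|f_i(1)|\le|f(1)|+CL^{-1}|f|.$$
Let $g_i$ be given by Lemma \ref{lem:local} for $f_i$, with $g_i=0$ if
$f_i=0$, and put $g=\sum g_i\circ\chi_i$. Write $(\d\chi_i)$ for
multiplication by this $1$-form. By the Leibniz rule,
$$ f-g\,\d=\sum_i(f_i-g_i\,\d)\circ\chi_i+\sum_ig_i\circ(\d\chi_i).$$
The $i$th terms are supported in $B_i$, where they are bounded by
$C|f_i-g_i\,\d|$ and $CL^{-1}|g_i|$. Since the multiplicity of the cover
is bounded,
$$ \|f-g\,\d\|\le C\|f(1)\|+CL^{-1}\|f\|.$$
Fix $L$ so that $CL^{-1}\le1/2$. Subtracting $g\,\d$ from $f$ does not
change $f(1)$. We may therefore iterate, and the Theorem follows.
\end{proof}

\subsection{Proof of Theorem D}
Let $B$ be the operator from Lemma \ref{lem:B} for $j=m$, and let $k_0$
be its order. Given $\psi\in C_c^\infty(\Om_b,E')$, the operator
$f(\varphi)=D^t(\varphi\psi)$ lies in $\ca{N}_m$. It satisfies
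$f(1)=D^t\psi$ and $\langle Bv,f\rangle=\langle v,\psi\rangle$. On the
other hand $\langle Bv,g\,\d\rangle=0$ for all $g\in\ca{N}^1_{m-1}$
supported in $\Om_b$, because $\d1=0$. The metric $\gamma$ is bounded
below independently of $\tau$. Hence Theorem \ref{th:division} gives
$$ |\langle v,\psi\rangle|\le C\|e^{-\Phi}Bv\|_{L^2}\inf_g\|f-g\,\d\|
 \le C\|e^{-\Phi}Bv\|_{L^2}\,\|e^{\Phi}D^t\psi\|_{L^2}.$$
By the Hahn--Banach theorem there exists $u$ with
$\|e^{-\Phi}u\|_{L^2}\le C\|e^{-\Phi}Bv\|_{L^2}$, such that
$\langle u,D^t\psi\rangle=\langle v,\psi\rangle$ for all $\psi$. \qed

\section{Existence and approximation}\label{sec:existence}
\subsection{Regularization}
We use the group action to improve the solutions given by Theorem D. A
distribution $\alpha$ on $G$ with small support near $e$ acts on sections
by $\alpha*u=\int\alpha(h)\,h\cdot u$, at the cost of shrinking the
domain slightly. This action commutes with $D$ and $D'$. If $\alpha$ is
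of class $C^k$, it maps $L^2_{\on{loc}}$ continuously to $C^k$, and maps
distributions of order $l\le k$ to $C^{k-l}$.

Let $\Delta\in U\g$ be the sum of the squares of a basis of $\g$. Given
$k$, cutting off local fundamental solutions of a high power $\Delta^N$
yields
\begin{equation}\label{eq:parametrix}
 \delta_e=\alpha*\Delta^N+\beta=\Delta^N*\alpha'+\beta'.
\end{equation}
Here $\alpha,\alpha'$ are of class $C^k$, $\beta,\beta'$ are smooth, and
all four have arbitrarily small support.

\begin{proposition}\label{prop:small}
Let $a<a'<b$, and let $v$ be a compatible distribution on $\Om$ that
vanishes on $\Om_{a'}$. For all $k$ and all $\eta>0$, there is a
distribution $u$ on $\Om_b$ with
$$ Du=v,\qquad\|u\|_{C^k(\Om_a)}<\eta.$$
If $v$ is smooth, $u$ can be chosen smooth.
\end{proposition}
\begin{proof}
Choose $a<a_1<a'$ and $b<b_1<b_2$. Suppose first that $v$ is of class
$C^{k_0}$ near $\overline{\Om_{b_2}}$. Theorem D for $\Om_{b_2}$ gives
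solutions $u_\tau$, for $\tau\ge\tau_0$, with
\begin{equation}\label{eq:utau}
 \|u_\tau\|_{L^2(\Om_{a_1})}\le Ce^{-c\tau},\qquad
 \|u_\tau\|_{L^2(\Om_{b_1})}\le Ce^{c'\tau},
\end{equation}
where $c,c'>0$.

If $v$ is smooth, apply this to $\Delta^Nv$ and to $v$, obtaining
solutions $u'_\tau$ and $u_\tau$. By \eqref{eq:parametrix},
$\alpha*u'_\tau+\beta*u_\tau$ is a solution of class $C^k$ near
$\overline{\Om_b}$. For large $\tau$ its norm in $C^k(\Om_a)$ is less
than $\eta/2$. Call it $u^{(k)}$, and construct $u^{(l)}$ in the same way
for each $l>k$. The difference $u^{(l+1)}-u^{(l)}$ lies in $\ker D$.
Convolving with a smooth approximate identity on $G$, we find smooth
$y_l\in\ker D$ within $2^{-l-2}\eta$ of it in $C^l(\Om_b)$. Then
$$ u=u^{(k)}+\sum_{l\ge k}\big(u^{(l+1)}-u^{(l)}-y_l\big)$$
is a smooth solution with the required bound.

If $v$ is a distribution, write $v=\Delta^N(\alpha'*v)+\beta'*v$ near
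$\overline{\Om_{b_2}}$, with $\alpha'*v$ of class $C^{k_0}$. After
increasing $k$ by $2N$ and decreasing $a'$ slightly, we are reduced to
the situation of \eqref{eq:utau}. Choose $\kappa$ with
$e^{c\kappa}>2^{k+\dim G}$, and then $l$ with $2^l>e^{c'\kappa}$. Let
$\rho$ be a smooth density on $\g$ with small support and integral $1$,
whose moments of orders $1,\ldots,l$ vanish. Let $\rho_i$ be its image
under $X\mapsto\exp(2^{-i}X)$, and put $\rho_{-1}=0$. Consider
$$ u=\sum_{i\ge0}(\rho_i-\rho_{i-1})*u_{\tau+\kappa i}.$$
By Taylor's formula, the value of the $i$th term on a test section in
$\Om_b$ is $O(2^{-il}e^{c'\kappa i})$. So the series converges as a
distribution, and $Du=v$. The norm of the $i$th term in $C^k(\Om_a)$ is
$O(2^{i(k+\dim G)}e^{-c(\tau+\kappa i)})$. The sum of these norms is less
than $\eta$ for large $\tau$.
\end{proof}

\subsection{Proof of Theorems A, B and C}
Let $v$ be compatible on $\Om$. Choose $a_0<a_1<a_2<\cdots$ tending to
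infinity, such that $v$ vanishes on $\Om_{a_1}$. This is always possible,
since $\Om_{a_1}$ may be empty. Fix $k$ and $\eta>0$. Using Proposition
\ref{prop:small} and cutoff functions, choose inductively sections $u_i$,
$i\ge1$, with compact support in $\Om$, such that
$$ D(u_1+\cdots+u_i)=v\ \text{ on }\Om_{a_{i+1}},\qquad
 \|u_i\|_{C^{k+i}(\Om_{a_{i-1}})}<2^{-i}\eta.$$
The series $u=\sum u_i$ converges to a solution of $Du=v$ on $\Om$. If
$v$ is smooth, the $u_i$ can be taken smooth, and then $u$ is smooth.
This proves Theorem A. Theorem B follows by Examples \ref{ex:convex},
with $G=H\times H$.

By iterating Lemma \ref{lem:formal}(a), we extend $D$ to a formally exact
complex of invariant operators. By Theorem A and Example
\ref{ex:convex}(a), its sheaves of smooth sections form a fine resolution
of $\ca{K}$. Theorem A for $\Om$ then gives $H^q(\Om,\ca{K})=0$ for
$q>0$.

Finally, let $y\in\ca{K}(\Om_b)$ and $a_0<a_1<b$. Choose
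$\chi\in C_c^\infty(\Om_b)$ equal to $1$ on $\Om_{a_1}$, and apply the
construction above to $v=D(\chi y)$. Then $\chi y-u$ lies in
$\ca{K}(\Om)$, and differs from $y$ by less than $\eta$ in
$C^k(\Om_{a_0})$. This proves Theorem C. \qed

\begin{remark}
Commutativity of the algebra of invariant scalar operators is not enough
for Theorem A. Let $H_3$ be the three-dimensional Heisenberg group. The
homogeneous space $(\on{U}(1)\ltimes H_3)/\on{U}(1)$ has this
commutativity property. Lewy's operator is an invariant operator between
two homogeneous line bundles on it. It is surjective on formal power
series, but not on smooth germs. What the proof uses is the {\em smooth}
dependence of the element $q_\nu(x,x')$ in \eqref{eq:swap} on the two
points.
\end{remark}

\appendix
\section{Proof of Theorem \ref{th:fock}}
All $L^2$ norms in this appendix are taken with the weight
$e^{-|\on{Re}z|^2}$. All constants are independent of $N\in\ca{Q}$. Write
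$\ca{V}_{-1}=\ca{O}\otimes E_o$, denote $\eps$ by $\delta$ as well, and
let $\ca{Z}_j\subset\ca{V}_{j-1}$ be the image sheaf of $\ca{V}_j$. By
Lemma \ref{lem:spencer} there are exact sequences
$$ 0\to\ca{Z}_{j+1}\to\ca{V}_j\to\ca{Z}_j\to0\qquad(0\le j\le n),$$
with $\ca{Z}_{n+1}=0$.

\begin{lemma}\label{lem:oka}
For each $r>0$ there are $r'>0$ and $C$ with the following property. Any
section $s$ of $\ca{Z}_j$ on a ball $B(z_0,r)$ has a lift $F$ to
$\ca{V}_j$ on $B(z_0,r')$, with
$\|F\|_{L^2(B(z_0,r'))}\le C\|s\|_{L^2(B(z_0,r))}$.
\end{lemma}
\begin{proof}
On $B(z_0,r)$, the weight is comparable to the squared modulus of the
exponential of a complex affine function. We may therefore ignore it.
Replacing $N$ by $e^{z_0\cdot\partial}N$, we may assume $z_0=0$. Since
$\ca{Q}$ is compact, it is enough to treat all $N$ near a given point
$N^0$. Choose bases of the $N_{m-j}$ depending continuously on $N$. Then
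\eqref{eq:spencer} becomes a complex of free sheaves, whose differentials
$\delta_N$ are polynomial matrices depending continuously on $N$.

For a compact polycylinder $P$, let $\ca{B}(P)$ be the Banach algebra of
functions that are continuous on $P$ and holomorphic in its interior. We
use Douady's theorem on privileged neighborhoods \cite[\S7]{do}. It says
that for a finite free resolution of a coherent sheaf near $0$, there are
arbitrarily small polycylinders $P$ with $0$ in their interior, such that
the associated complex of free $\ca{B}(P)$-modules is exact except at its
last term, with closed and complemented kernels and images. Choose such a
$P\subset B(0,r/2)$ for $N^0$. There are then bounded linear maps $k$ with
$\delta_{N^0}k+k\delta_{N^0}=1$ in all degrees $j\ge0$.

For $N$ near $N^0$, the operator $\Gamma=\delta_Nk+k\delta_N$ has a
uniformly bounded inverse in these degrees, and commutes there with
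$\delta_N$. By Cartan's Theorem B we have $s=\delta_NF'$ near $P$ for
some $F'$. Then
$$ F'=\delta_N\Gamma^{-1}kF'+\Gamma^{-1}ks.$$
Hence $F=\Gamma^{-1}ks$ is a lift of $s$. It satisfies
$\sup_P|F|\le C\sup_P|s|\le C\|s\|_{L^2(B(0,r))}$.
\end{proof}

\begin{lemma}\label{lem:dbar}
Let $U\subset\C^n$ be open and convex, and let $q\ge1$. Every
$\bar\partial$-closed $(0,q)$-form $\omega$ of class $L^2$ on $U$, with
values in $\ca{V}_j$, has a $\bar\partial$-primitive with values in
$\ca{V}_j$ and of norm at most $C\|\omega\|$. The constant does not
depend on $U$.
\end{lemma}
\begin{proof}
The statement does not depend on the inner product on $W_{m-j}$. Make the
monomials orthogonal, with $|w^\alpha|=R^{|\alpha|}$. Then
$\|\partial_i\|\le m/R$. Let $\pi(z)$ be the orthogonal projection onto
$\ca{V}_j(z)$. Its real derivative in the direction $\zeta\in\C^n$ is the
sum of $(1-\pi)(\zeta\cdot\partial)\pi$ and its adjoint. Thus
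$\bar\partial\pi=O(1/R)$, uniformly in $z$ and $N$.

The Levi form of $|\on{Re}z|^2$ is constant and positive. By
H\"ormander's estimate \cite[Lemma 4.4.1]{ho}, there is a form $\beta$
with values in $W_{m-j}\otimes\wedge^j\C^n$ such that
$\bar\partial\beta=\omega$ and $\|\beta\|\le C_0\|\omega\|$. Here $C_0$
does not depend on $U$ or $R$. The form
$$ \omega-\bar\partial(\pi\beta)=-\bar\partial\pi\wedge\beta$$
is closed. It takes values in $\ca{V}_j$, because this subbundle is
holomorphic. For large $R$ its norm is at most $\frac12\|\omega\|$. The
Lemma follows by iteration.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:fock}]
Let $\ca{U}_r$ be the cover of $\C^n$ by the balls of radius $r$ with
centers in $\frac{r}{2n}\Z^{2n}$. We use \v{C}ech cochains for these
covers, with coboundary $\check\delta$. The norm of a cochain is the
$\ell^2$ sum of the $L^2$ norms of its components. To refine to
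$\ca{U}_{r'}$, for $r'\ll r$, we assign to the ball with center $z_0$ a
member of $\ca{U}_r$ containing $B(z_0,r/2)$. Each step below increases
norms by at most a constant factor, which may depend on the radii.

First, a cocycle $c$ of degree $q\ge1$ with values in $\ca{V}_j$ is a
coboundary. A partition of unity with bounded derivatives gives cochains
$c_i$, for $0\le i<q$, of \v{C}ech degree $q-1-i$ and type $(0,i)$. They
satisfy $\check\delta c_0=c$ and $\check\delta c_{i+1}=\bar\partial c_i$,
and $\bar\partial c_{q-1}$ is a global closed form. Subtracting from
$c_{q-1}$ a global primitive, given by Lemma \ref{lem:dbar}, we may
assume $\bar\partial c_{q-1}=0$. If $c_{i+1}$ is $\bar\partial$-closed,
the same Lemma on the intersections of the balls gives
$c_{i+1}=\bar\partial\beta$. Replacing $c_i$ by $c_i-\check\delta\beta$
makes it $\bar\partial$-closed too. In the end $c_0$ is holomorphic, as
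required.

Next we prove the following by descending induction on $j$. After
refinement, every cocycle with values in $\ca{Z}_j$ lifts to a cocycle
with values in $\ca{V}_j$, and hence is a coboundary if its degree is
positive. For $j=n+1$ there is nothing to prove. Let $c$ be a $q$-cocycle
with values in $\ca{Z}_j$. By Lemma \ref{lem:oka}, after refinement it
lifts to a cochain $c'$ with values in $\ca{V}_j$. Then $\check\delta c'$
is a $(q+1)$-cocycle with values in $\ca{Z}_{j+1}$. By induction, after a
further refinement it equals $\check\delta c''$, where $c''$ has values
in $\ca{Z}_{j+1}$. Thus $c'-c''$ is a cocycle lifting $c$.

For $q=0$, this says that a global section of $\ca{Z}_j$ of finite norm
has a global lift to $\ca{V}_j$, with a uniform bound. Applying it to the
section $\eps F$ of $\ca{Z}_0$, we obtain $F_0$ with $\eps F_0=\eps F$
and $\|F_0\|\le C\|\eps F\|$. Applying it to the section $F-F_0$ of
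$\ca{Z}_1$, we obtain $F_1$ with $\delta F_1=F-F_0$ and
$\|F_1\|\le C\|F\|$.
\end{proof}

\end{document}
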